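\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Fitt}{\mathrm{Fitt}}
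\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cok}{\mathrm{cok}}
\newcommand{\Nv}{\mathrm{N}v}

\title[Fitting invariants of minus ray class groups]{Non-commutative Fitting invariants\\ of minus ray class groups and\\ the strong Brumer--Stark property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/K$ be a finite Galois CM-extension and let $p$ be an odd prime. We compute the non-commutative Fitting invariant of the minus $p$-part of every ray class group of $L$ with Galois-stable modulus, and that of its Pontryagin dual. Each is the product of a Stickelberger element and a factor built from local data. This turns a conditional containment of Johnston and Nickel into an unconditional equality, with no restriction on the Galois group, the ramification, the modulus or the roots of unity. We also find the optimal local condition under which the dual can be removed from their containment.
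\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be a finite Galois CM-extension of number fields with group $G$. Thus $K$ is totally real, $L$ is a CM field, and complex conjugation is a central element $j$ of $G$. Fix an odd prime $p$ and put $\Lambda=\Z_p[G]/(1+j)$. Let $S$ and $T$ be disjoint finite sets of primes of $K$ such that $S$ contains the ramified primes and no non-trivial root of unity in $L$ is congruent to $1$ modulo all primes above $T$. The values at $s=0$ of the Artin $L$-functions of $L/K$ define a Stickelberger element $\theta_S^T$ in the centre of $\Q_p\otimes\Lambda$. We write $A_L^T$ for the minus $p$-part of the ray class group of $L$ modulo the product of the primes above $T$.

Johnston and Nickel \cite[Theorem 5.2]{JN19} proved that
\begin{equation}\label{eq:JN}
(\theta_S^T)^\sharp\in\Fitt^{\max}_\Lambda\bigl((A_L^T)^\vee\bigr),
\end{equation}
provided that $S$ contains the $p$-adic primes and that the relevant case of the equivariant Iwasawa main conjecture (EIMC) holds. (They use the Stickelberger element defined by $p$-adic $L$-functions, which equals $\theta_S^T$ by later work of Ellerbrock and Nickel \cite{EN}.) The containment \eqref{eq:JN} implies the $p$-parts of the non-abelian Brumer and Brumer--Stark conjectures of \cite{Ni11}. The corresponding assertion without the dual, $\theta_S^T\in\Fitt^{\max}_\Lambda(A_L^T)$, is called the strong Brumer--Stark property. By work of Greither and Kurihara \cite{GK}, it can fail.

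For abelian $G$, both Fitting ideals are now known. Dasgupta and Kakde \cite{DK} proved the formula for the Fitting ideal of $(A_L^T)^\vee$ that Kurihara \cite{Ku} had conjectured following Greither \cite{Gr}. The minus part of the equivariant Tamagawa number conjecture (ETNC) was deduced from their results in \cite{BBDS,DKS}, and it determines the Fitting ideal of $A_L^T$ by a theorem of Atsuta and Kataoka \cite{AK}. For non-abelian $G$, the EIMC is known if a $\mu$-invariant vanishes \cite{RW11,Kak} or if the Sylow $p$-subgroups are abelian \cite{JN20}. The minus $p$-part of the ETNC is known in the second case \cite{Ni21,DKS}, and under further hypotheses in the first \cite{Ni16,Bu20}. There are also annihilation results for nilpotent $G$ \cite{EN}.

Our main theorem determines both Fitting invariants unconditionally, for every $G$ and every $G$-stable modulus. The modulus may be wild, and it may involve ramified primes. If $A$ is the minus $p$-part of such a ray class group and no non-trivial $p$-power root of unity is congruent to $1$ for the modulus, then
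\begin{equation}\label{eq:intro}
\begin{aligned}
\nr(e_{L/K})\cdot\Fitt^{\max}_\Lambda(A)&=\theta\cdot\Fitt^{\max}_\Lambda(B),\\
\nr(e_{L/K})\cdot\Fitt^{\max}_\Lambda(A^\vee)&=\theta^\sharp\cdot\Fitt^{\max}_\Lambda(B^\vee).
\end{aligned}
\end{equation}
Here $\theta$ is the Stickelberger element with no Euler factors removed, $e_{L/K}$ is the product of the ramification indices, and $B$ is a finite module given by generators and relations in terms of local Galois groups. A variant covers the remaining moduli, and in particular the class group itself. As a special case we obtain \eqref{eq:JN} without the EIMC and without the condition on $p$-adic primes.

The formulae show two phenomena that do not occur for abelian $G$. First, the strong Brumer--Stark property can fail for tamely ramified extensions; we give an example of degree $12$ over $\Q$. We prove that the property holds if, at each ramified prime, either the decomposition group contains $j$ or the inertia group is cyclic and central in it modulo a subgroup of order prime to $p$. We also prove that this local condition cannot be weakened. Second, the local factor in \eqref{eq:intro} is in general not a product over the ramified primes, as it is in Kurihara's formula.

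The proof has two parts. The first compares $A$ with $B$ inside a Tate sequence, and gives \eqref{eq:intro} up to a defect that is independent of the modulus. It uses the local modules of Ritter and Weiss \cite{RW96}, as in \cite{Gr,Ku,AK}, and Kataoka's idea of shifting Fitting invariants \cite{Kat}. The second part shows that the defect is trivial, which amounts to proving the minus $p$-part of the ETNC. We reduce this to the abelian case by means of the M\"obius--Wall congruences and an induction modelled on that of Ritter and Weiss \cite{RW11}. One has to divide these congruences by Stickelberger elements, which is where $\mu=0$ is usually needed. We use auxiliary cyclic extensions instead. Auxiliary extensions were used to avoid trivial zeros by Wiles \cite{Wi}, and to cancel Euler factors in \cite{BBDS,DKS}.

In \S\ref{sec:alg} we prove two algebraic lemmas. In \S\ref{sec:modules} we define the modules to be compared, and in \S\ref{sec:main} we state the results. The two parts of the proof occupy \S\ref{sec:compare} and \S\ref{sec:defect}. The corollaries and examples are treated in \S\ref{sec:explicit}. Our methods do not apply to $p=2$.

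\subsection*{Notation and conventions}
Modules are left modules, and matrices act on row vectors from the right. A prime is a finite place, and archimedean places are omitted from all sets of places. We abbreviate `cohomologically trivial' to `c.t.'. We use the following notation.

\medskip
\begin{tabular}{ll}
$\zeta(R)$ & the centre of a ring $R$\\
$\nr$ & the reduced norm\\
$\sharp$ & the anti-involution of a group ring given by $g\mapsto g^{-1}$\\
$M^\vee$ & the Pontryagin dual of $M$, with contragredient action\\
$M(p)$, $M^-$ & the pro-$p$ completion of $M$, and the part on which $j=-1$\\
$\cl_{L,S}$ & the class group of $L$ modulo the primes above $S$\\
$S_p$, $S_\ram$ & the primes of $K$ above $p$, and those ramified in $L$\\
$\Nv$ & the absolute norm of a prime $v$\\
$K_\infty$ & the cyclotomic $\Z_p$-extension of $K$
\end{tabular}

\section{Algebraic preliminaries}\label{sec:alg}

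\subsection{Non-commutative Fitting invariants}
In this subsection $\Lambda$ is any direct factor of the ring $\Z_p[G]$, and $\cQ=\Q_p\otimes\Lambda$. Let $\cR\subset\cQ^b$ be a full $\Lambda$-lattice. We write $\cD(\cR)$ for the $\zeta(\Lambda)$-submodule of $\zeta(\cQ)$ generated by the elements $\nr(H)$, where $a\ge0$ and $H$ is a square matrix of size $b+a$ whose rows lie in $\cR\oplus\Lambda^a$. For $g\in\GL_b(\cQ)$ the definition gives
\begin{equation}\label{eq:D}
\begin{gathered}
\cD(\cR\oplus\Lambda)=\cD(\cR),\qquad \cD(\cR g)=\nr(g)\cD(\cR),\\
\cD(\cR)\cD(\cR')\subseteq\cD(\cR\oplus\cR').
\end{gathered}
\end{equation}

For a finite module $M\simeq\Lambda^b/\cR$ we put $\Fitt(M)=\cD(\cR)$. This is independent of the presentation: if $\pi$ and $\pi'$ are two surjections from free modules onto $M$, then both $(\pi,0)$ and $(0,\pi')$ differ from $(\pi,\pi')$ by a unipotent automorphism. Thus $\Fitt(M)$ is generated by the reduced norms of all square matrices whose cokernel surjects onto $M$. It is the maximal Fitting invariant $\Fitt^{\max}_\Lambda(M)$ of \cite{Ni10,JN19}, and it is stable under multiplication by $\nr(\Lambda^\times)$.

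If $M$ is c.t., then $\cR$ is projective. It is then free by Swan's theorem, say $\cR=\Lambda^bH$. We write $c(M)$ for the class of $\nr(H)$ in $\zeta(\cQ)^\times/\nr(\Lambda^\times)$. This class is multiplicative in short exact sequences, and $c(M^\vee)=c(M)^\sharp$ if $\Lambda^\sharp=\Lambda$. The next lemma is of the kind on which \cite{Kat} is based.

\begin{lemma}\label{lem:shift}
Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of finite $\Lambda$-modules. If $M_1$ is c.t., then $\Fitt(M)=c(M_1)\Fitt(M_2)$. If $M_2$ is c.t., then $\Fitt(M)=c(M_2)\Fitt(M_1)$.
\end{lemma}

\begin{proof}
Choose surjections $\Lambda^{b_i}\to M_i$ and a compatible surjection $\Lambda^{b_1}\oplus\Lambda^{b_2}\to M$. The kernels form an exact sequence $0\to\cR_1\to\cR\to\cR_2\to0$ in which one end is free. The sequence splits, because free modules are both projective and injective among $\Lambda$-lattices. Hence $\cR$ is the image of $\cR_1\oplus\cR_2$ under a unipotent matrix over $\cQ$, and we apply \eqref{eq:D}.
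\end{proof}

\subsection{A criterion for reduced norms of units}\label{subsec:log}
Let $\cO$ be the ring of integers of a finite unramified extension of $\Q_p$, with Frobenius $\mathrm{Fr}$ and residue field $k$. Let $P$ be a finite $p$-group. We view $u\in\zeta(\Q_p\otimes\cO[P])$ as a multiplicative function on the characters of $P$. For $H\le P$ we define $\res_Hu$ by $\chi\mapsto u(\ind_H^P\chi)$, and we write $u_H$ for its image in $\Q_p\otimes\cO[H^\ab]$.

Let $\mathcal{C}(P)$ be the free $\cO$-module on the conjugacy classes of $P$, and put $\Phi(\sum a_g[g])=\sum\mathrm{Fr}(a_g)[g^p]$. The operator $1-\Phi/p$ is injective, because $\Phi$ has only finitely many distinct powers. If the values of $u$ are units, define $\log u\in\Q_p\otimes\mathcal{C}(P)$ by $\chi(\log u)=\log_pu(\chi)$. We use the following results of Oliver, Taylor and Wall \cite[Theorems 6.2, 6.6 and 7.3]{Ol}.
\begin{itemize}
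\item[(L1)] The map $(1-\Phi/p)\log$ sends $\nr(\cO[P]^\times)$ onto the kernel of the map $\mathcal{C}(P)\to P^\ab$ given by $\sum a_g[g]\mapsto\prod g^{\mathrm{Tr}(a_g)}$.
\item[(L2)] If $u\in\nr(\cO[P]^\times)$ and $\log u=0$, then $u=\nr(ag)$ for a root of unity $a\in\cO$ and some $g\in P$.
\end{itemize}

Now let $P$ be non-abelian with centre $Z$, and put $p^n=[P:Z]$. Fix $z\in Z\cap[P,P]$ of order $p$. We call $u$ \emph{normalised} if $u(\chi)=1$ whenever $z\in\ker\chi$. For $N\trianglelefteq P$ we write $\tr_{P/N}$ for the sum of the conjugates under $P/N$.

\begin{lemma}\label{lem:criterion}
Let $x$ be a coset of $\nr(\cO[P]^\times)$ whose elements have unit values. Suppose that
\begin{enumerate}
\item[(i)] $x$ contains a normalised element;
\item[(ii)] $\res_Hx\subseteq\nr(\cO[H]^\times)$ for every proper subgroup $H\supseteq Z$;
\item[(iii)] for every normalised $u\in x$ and every proper normal subgroup $N\supseteq Z$,
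\[u_N-1\in\tr_{P/N}\cO[N^\ab]+p^n\cO[N^\ab].\]
\end{enumerate}
Then $x$ is the trivial coset.
\end{lemma}

\begin{proof}
Let $u\in x$ be normalised, and write $t=\log u=\sum t_g[g]$. Let $H\supseteq Z$. The image of $\log\res_Hu$ in $\Q_p\otimes\mathcal{C}(H/\langle z\rangle)$ is zero, so $\Phi$ kills $\log\res_Hu$. If $H\neq P$, this element therefore lies in $\mathcal{C}(H)$, by (ii) and (L1). The formula for an induced character gives
\[\log\res_Hu=\sum_{[g]}t_g\sum_{sH,\ s^{-1}gs\in H}[s^{-1}gs].\]
If $g\notin Z$ and $H$ is the centraliser of $g$, the coefficient of $[g]$ here is $t_g$. Hence $t_g\in\cO$. If $g\in Z$, the coefficient of $g$ in $\log u_Z$ is $p^nt_g$. Since $u_Z\equiv1\bmod p^n$ by (iii), we again have $t_g\in\cO$.

Thus $t\in\mathcal{C}(P)$, $\Phi t=0$, and $t$ has image zero in $\cO[P^\ab]$. By (L1) there is $y\in\cO[P]^\times$ with $\log\nr(y)=t$. By (L2) for $P/\langle z\rangle$, we may choose $y$ so that $\nr(y)$ is normalised. Dividing $u$ by $\nr(y)$, we may assume that $\log u=0$.

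We have $u(\chi)=1$ for linear $\chi$. A non-linear irreducible character $\chi$ is induced from a subgroup $N\supseteq Z$ of index $p$. By (ii) and (L2), $\res_Nu=\nr(ah)$ with $h\in N$ and $a$ a root of unity. By (iii), the coefficient of $1$ in $ah-1\in\cO[N^\ab]$ is divisible by $p$. Hence $h\in[N,N]$ and $a=1$, and so $u(\chi)=1$.
\end{proof}

\section{Ray class groups and local modules}\label{sec:modules}

From now on $L/K$, $G$, $p$ and $\Lambda$ are as in the introduction.

\subsection{Stickelberger elements}
For each prime $v$ of $K$ fix a prime $w$ of $L$ above it. Let $G_v$ and $I_v$ be its decomposition and inertia groups, and let $\phi_v\in G_v$ be an arithmetic Frobenius element. Put
\[\nu_v=\sum_{x\in I_v}x,\qquad e_v=\frac{\nu_v}{|I_v|},\qquad\epsilon_v=1-\phi_v^{-1}e_v,\qquad e_{L/K}=\prod_v|I_v|.\]
We write $e_{G_v}$ for the idempotent $|G_v|^{-1}\sum_{g\in G_v}g$.

Let $\theta\in\zeta(\cQ)^\times$ be the element whose component at an odd irreducible character $\chi$ is the non-zero Artin $L$-value $L(0,\check\chi)$, where $\check\chi$ is the contragredient of $\chi$. It has rational coefficients by Siegel's theorem. Call a finite set $T$ of unramified primes \emph{admissible} if no non-trivial $p$-power root of unity in $L$ is congruent to $1$ modulo all primes above $T$. For finite $S$ disjoint from $T$ we have
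\[\theta_S^T=\theta\prod_{v\in S}\nr(\epsilon_v)\prod_{v\in T}\nr(1-\Nv\,\phi_v^{-1}).\]
We write $\theta^T$ or $\theta_S$ when the first or the second product is omitted.

\subsection{Ray class groups}
Put $J_v=\bigl(\prod_{w'\mid v}L_{w'}^\times\bigr)(p)^-$, and let $U_v\subseteq J_v$ be the submodule given by the local units. We write these modules additively. A subscript $S$ denotes the direct sum over $v\in S$. Let $U=\prod_vU_v$, and let $\mu\subset U$ be the group of $p$-power roots of unity in $L$.

For an open $\Lambda$-submodule $\cU\subseteq U$, let $A_\cU$ be the quotient of the minus $p$-part of the id\`ele class group of $L$ by the image of $\cU$. This is a finite module. The minus $p$-part of any ray class group with $G$-stable modulus has this form, with $\cU$ given by the units congruent to $1$. In particular $A_U=\cl_L(p)^-$.

\subsection{Local modules}\label{subsec:local}
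Let $V_v$ be the compact $\Lambda$-module that receives the universal continuous crossed homomorphism $d:\Gal(L_w^\ab/K_v)\to V_v$. Thus $V_v$ is generated by symbols $dg$, subject to $d(gh)=dg+g\,dh$. Local class field theory gives an exact sequence
\begin{equation}\label{eq:local}
0\longrightarrow J_v\longrightarrow V_v\xrightarrow{\ \partial_v\ }\Lambda\longrightarrow D_v\longrightarrow0,
\end{equation}
where $\partial_v(dg)=g-1$ and $D_v=\Lambda\otimes_{\Z_p[G_v]}\Z_p$. Up to sign, this sequence is induced by the local fundamental class, and $V_v$ is c.t.; see \cite{RW96}.

Let $s$ be the crossed homomorphism with values in $\Lambda e_v$ that vanishes on inertia and sends Frobenius elements to $\phi_ve_v$. Then $dg\mapsto(g-1)(1-e_v)+s(g)$ defines a $\Lambda$-linear map $\iota_v:V_v\to\cQ$. If $\tilde x$ is an element of the inertia group lifting $x\in I_v$, and $\tilde\phi$ is a Frobenius element lifting $\phi_v$, then
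\[\iota_v(d\tilde x)=x-1,\qquad\iota_v(d\tilde\phi)=\phi_v-1+e_v.\]
It follows that
\begin{equation}\label{eq:iota}
\partial_v(y)=\iota_v(y)\epsilon_v,\qquad\iota_v(a)=\ord_w(a)\,[G_v:I_v]\,e_{G_v}
\end{equation}
for $y\in V_v$ and $a\in L_w^\times$. Hence $\iota_v$ has kernel $U_v$, and its image is the lattice
\[W_v=\sum_{x\in I_v}\Lambda(x-1)+\Lambda(\phi_v-1+e_v).\]
The element $b_v=\nu_v\phi_v^{-1}d\tilde\phi-\sum_{x\in I_v}d\tilde x$ of $V_v$ satisfies $\iota_v(b_v)=|I_v|$.

\begin{definition}
Let $\cU\subseteq U$ be an open submodule. Choose a finite set $S\supseteq S_\ram$ such that $\cU=\cU_S\times\prod_{v\notin S}U_v$ with $\cU_S\subseteq U_S$. We put
\[B_\cU=V_S\Big/\Bigl(\cU_S+\sum_{v\in S}\Lambda b_v\Bigr).\]
\end{definition}

This module is finite. It is independent of $S$, because $V_v=U_v\oplus\Lambda b_v$ for unramified $v$. Our results hold for any choice of the lifts in $b_v$.

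\section{Statement of the main theorem and corollaries}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $L/K$ be a finite Galois CM-extension, let $p$ be an odd prime, and let $\cU\subseteq U$ be an open $\Lambda$-submodule.
\begin{enumerate}
\item[(i)] If $\mu\cap\cU=0$, then
\begin{align*}
\nr(e_{L/K})\,\Fitt(A_\cU)&=\theta\,\Fitt(B_\cU),\\
\nr(e_{L/K})\,\Fitt(A_\cU^\vee)&=\theta^\sharp\,\Fitt(B_\cU^\vee).
\end{align*}
\item[(ii)] In general, choose an open c.t.\ submodule $\cU_0\subseteq\cU$ with $\mu\cap\cU_0=0$, and an exact sequence
\[0\longrightarrow\cU/\bigl(\cU_0+(\mu\cap\cU)\bigr)\longrightarrow(\Lambda/p^a\Lambda)^b\longrightarrow B'\longrightarrow0.\]
Then both formulae in \textup{(i)} hold with $B_\cU$ replaced by $B_{\cU_0}\oplus B'$ and $e_{L/K}$ replaced by $p^{ab}e_{L/K}$.
\end{enumerate}
\end{theorem}

The choices in (ii) are possible because $U_S$ has a free submodule of finite index, by the normal basis theorem, and because $\Lambda/p^a\Lambda$ is self-dual.

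To make the theorem explicit for $A_L^T$, we need the following notions.

\begin{definition}
A Galois extension of local fields with group $D$ and inertia group $I$ is \emph{$p$-cyclic} if $I$ has a normal subgroup $I'$ of order prime to $p$ such that $I/I'$ is a cyclic $p$-group. It is \emph{$p$-central} if, in addition, $D$ acts trivially on $I/I'$. We apply these terms to $v$ when they apply to $L_w/K_v$.
\end{definition}

Every prime is $p$-cyclic, except possibly a wildly ramified prime above $p$. If $v$ is $p$-cyclic, choose a positive integer $q_v$ such that $\phi_v$ acts on $I_v/I_v'$ as the $q_v$th power map. If $v\nmid p$, one can take $q_v=\Nv$. Define lattices in $\cQ$ by
\begin{align*}
\cY_v&=\Lambda\nu_v+\Lambda(1-\phi_ve_v),\\
\cZ_v&=\begin{cases}\Lambda\epsilon_v&\text{if }j\in G_v,\\
\Lambda\nu_v+\Lambda(1-q_v\phi_v^{-1}e_v)&\text{if $j\notin G_v$ and $v$ is $p$-cyclic.}\end{cases}
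\end{align*}

\begin{corollary}\label{cor:explicit}
Let $T$ be admissible. With all direct sums taken over $v\in S_\ram$, we have
\begin{align*}
\Fitt\bigl((A_L^T)^\vee\bigr)&=(\theta^T)^\sharp\,\cD\bigl(\textstyle\bigoplus\cY_v\bigr),\\
\Fitt(A_L^T)&=\theta^T\,\nr(e_{L/K})^{-1}\,\Fitt\bigl(\textstyle\bigoplus W_v/|I_v|\Lambda\bigr).
\end{align*}
If every ramified prime $v$ with $j\notin G_v$ is $p$-cyclic, then $\Fitt(A_L^T)=\theta^T\,\cD(\bigoplus\cZ_v)$.
\end{corollary}

For abelian $G$ we have $\cD(\bigoplus\cY_v)=\prod\cY_v$, and the first formula is that of Dasgupta and Kakde. For any $G$ we have $\epsilon_v^\sharp\in\cY_v$. Together with \eqref{eq:D} and \cite[Proposition 3.9]{JN19}, this gives the following.

\begin{corollary}
The containment \eqref{eq:JN} holds for every admissible $T$ and every finite $S\supseteq S_\ram$ disjoint from $T$. Hence the $p$-parts of the non-abelian Brumer and Brumer--Stark conjectures hold for $L/K$.
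\end{corollary}

The last result says when the dual can be removed.

\begin{corollary}\label{cor:strong}
\textup{(i)} Suppose that every ramified prime $v$ with $j\notin G_v$ is $p$-central. Then $\theta_S^T\in\Fitt(A_L^T)$ for every admissible $T$ and every finite $S\supseteq S_\ram$ disjoint from $T$.

\textup{(ii)} Take any finite Galois extension of non-archimedean local fields of characteristic $0$ that is not $p$-central. It is the completion at a prime $v_0$ of a Galois CM-extension $L/K$ such that $j\in G_v$ for every ramified $v\ne v_0$, and $\theta_{S_\ram}^T\notin\Fitt(A_L^T)$ for every admissible $T$.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}: comparison with the local module}\label{sec:compare}

\subsection{A Tate sequence}
Call a finite set $S$ \emph{large} if it contains $S_p\cup S_\ram$ and $\cl_{L,S}=0$. Let $S$ be large. The module $E_S=\cO_{L,S}^\times(p)^-$ embeds into $J_S$, and $E_S\cap U_S=\mu$. Put $X_S=J_S/E_S$.

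Tate's canonical class \cite{Ta} gives an element of $\Ext^2_\Lambda(D_S,E_S)$ whose image in $\Ext^2_\Lambda(D_S,J_S)$ is the sum of the local fundamental classes. Both elements induce isomorphisms on the Tate cohomology of every subgroup of $G$. Hence $X_S$ is c.t., and so $\Ext^i_\Lambda(M,X_S)=0$ for every $\Lambda$-lattice $M$ and every $i\ge1$.

In particular, the projection $J_S\to X_S$ extends to a map $V_S\to X_S$. Its kernel $\Pi$ is c.t., and \eqref{eq:local} gives an exact sequence
\begin{equation}\label{eq:tate}
0\longrightarrow E_S\longrightarrow\Pi\xrightarrow{\ (\partial_v)\ }\Lambda^S\longrightarrow D_S\longrightarrow0.
\end{equation}
Up to sign, this represents Tate's class, since $\Ext^2_\Lambda(D_S,E_S)\to\Ext^2_\Lambda(D_S,J_S)$ is injective.

The map $\iota=(\iota_v):\Pi\to\cQ^S$ has kernel $\mu$, and its image is a full lattice because $X_S/U_S$ is finite. Choose a free submodule $\Pi_0\subseteq\Pi$ of finite index, and write $\iota(\Pi_0)=\Lambda^Sg$ with $g$ an invertible matrix over $\cQ$. The class
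\[\xi=\nr(g)\,c(\Pi/\Pi_0)^{-1}\in\zeta(\cQ)^\times/\nr(\Lambda^\times)\]
is independent of $\Pi_0$, because $c$ is multiplicative.

\begin{prop}\label{prop:compare}
The class $\xi$ depends only on $L/K$ and $p$. Theorem \ref{thm:main} holds with $\theta$ replaced by $\xi$.
\end{prop}

\begin{proof}
Suppose first that $\cU=\cU_S\times\prod_{v\notin S}U_v$ and $\mu\cap\cU=0$. Both $\Pi$ and the free module $F=\bigoplus_{v\in S}\Lambda b_v$ embed into $V=V_S/\cU_S$, and
\[A_\cU=V/\Pi,\qquad B_\cU=V/F.\]
Choose $a$ such that $p^aF\subseteq\Pi$ inside $V$. Taking $\Pi_0=p^aF$, we find that
\[c(\Pi/p^aF)=\xi^{-1}\,\nr(e_{L/K})\,c(F/p^aF).\]
We obtain (i) by applying Lemma \ref{lem:shift} to the exact sequences
\begin{gather*}
0\to\Pi/p^aF\to V/p^aF\to A_\cU\to0,\\
0\to F/p^aF\to V/p^aF\to B_\cU\to0
\end{gather*}
and to their duals. If $\cU$ is c.t., then so are all these modules, and
\begin{equation}\label{eq:xi}
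\nr(e_{L/K})\,c(A_\cU)=\xi\,c(B_\cU).
\end{equation}
This shows that $\xi$ does not depend on the map $V_S\to X_S$ and does not change when $S$ is enlarged. So we may always take $S$ as large as $\cU$ requires.

In (ii), the module $\cU/(\cU_0+(\mu\cap\cU))$ is the kernel of the surjection $A_{\cU_0}\to A_\cU$. Form the push-out of its embeddings into $A_{\cU_0}$ and $(\Lambda/p^a\Lambda)^b$. This is an extension of $B'$ by $A_{\cU_0}$, and also an extension of $A_\cU$ by $(\Lambda/p^a\Lambda)^b$. Lemma \ref{lem:shift} gives
\[\nr(p^{ab})\,\Fitt(A_\cU)=c(A_{\cU_0})\,\Fitt(B'),\]
and likewise for the duals. Now use \eqref{eq:xi} for $\cU_0$, and Lemma \ref{lem:shift} once more.
\end{proof}

\subsection{The defect}
It remains to show that the class $x_{L/K}=\theta\xi^{-1}$ is trivial.

\begin{prop}\label{prop:etnc}
The class $x_{L/K}$ is trivial if and only if the minus $p$-part of the ETNC holds for $L/K$. Moreover:
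\begin{enumerate}
\item[(i)] it is compatible with passage to Galois CM-subextensions of $L/K$, and with restriction to subgroups of $G$ containing $j$;
\item[(ii)] it is trivial if $G$ is abelian;
\item[(iii)] if it is trivial for all extensions whose group is the product of a $p$-group and an abelian group of order prime to $p$, then it is always trivial.
\end{enumerate}
\end{prop}

\begin{proof}
The ETNC asserts the vanishing of an element $T\Omega(L/K,0)$, defined in \cite[\S2.1]{Bu01} and independent of $S$. This element compares the leading term at $s=0$ of the $S$-truncated equivariant $L$-function with the Euler characteristic of a Tate sequence, trivialised by the Dirichlet regulator. We identify $\C$ with $\C_p$ and compute minus $p$-parts. The leading term is
\[\theta\prod_{v\in S}\nr\bigl(\epsilon_v+\log(\Nv)e_{G_v}\bigr).\]

Use $\iota$ to identify $\Q_p\otimes\Pi$ with $\cQ^S$. By \eqref{eq:iota}, the middle map in \eqref{eq:tate} becomes multiplication by $\epsilon_v$ in the $v$th coordinate. Its kernel and cokernel there are $\cQ e_{G_v}$, on which the regulator is $\pm\log\Nv$, again by \eqref{eq:iota}. So the Euler characteristic is
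\[\xi\prod_{v\in S}\nr\bigl(\epsilon_v+\sigma\log(\Nv)e_{G_v}\bigr),\]
where the sign $\sigma$ depends only on conventions, and not on $L/K$, $S$ or $v$. If $\sigma$ were $-1$, then adding a prime $v$ to $S$ would show that $\nr(1-2e_{G_v})\in\nr(\Lambda^\times)$. This is false when $G$ is cyclic of order $2p$ and $|G_v|=p$. Hence $\sigma=1$, and $x_{L/K}$ corresponds to the minus $p$-part of $T\Omega(L/K,0)$.

Now (i) is the functoriality of $T\Omega(L/K,0)$ proved in \cite[\S2.1]{Bu01}, and (ii) is \cite[Theorem 1]{DKS}; see also \cite{BBDS}. The class $x_{L/K}$ has finite order by \cite[Theorem 1]{Ni21}. It therefore suffices to treat groups that are $p$-elementary or the product of a $p$-elementary group and $\langle j\rangle$; see \cite[Proposition 6.2]{Ni16}. This gives (iii).
\end{proof}

\begin{lemma}\label{lem:matrix}
Let $\Lambda'$ be a direct factor of $\Lambda$ with $\Lambda'\mu=0$, and let $u$ represent the component of $x_{L/K}$ at $\Lambda'$. For every finite $\Sigma\supseteq S_\ram$ there is a square matrix $H$ over $\Lambda'$ such that $\theta_\Sigma=u\,\nr(H)$ in this component, together with an exact sequence
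\[0\to\Lambda'\cl_{L,\Sigma}(p)\to\cok(H)\to\Lambda'D_\Sigma\to0.\]
\end{lemma}

\begin{proof}
Let $S\supseteq\Sigma$ be large. Consider the map $V_S\to\Lambda^S$ with components $\partial_v$ for $v\in\Sigma$ and $\iota_v$ for $v\notin\Sigma$. Its kernel is $J_\Sigma\oplus U_{S\setminus\Sigma}$ and its cokernel is $D_\Sigma$. The module $\Lambda'\Pi$ is c.t.\ and torsion-free, and hence free. Choose a basis in which the matrix of $\iota$ has reduced norm $\theta u^{-1}$, and let $H$ be the matrix of the above map on $\Lambda'\Pi$. The first claim follows from \eqref{eq:iota}. The second follows from $V_S/(\Pi+J_\Sigma+U_{S\setminus\Sigma})=\cl_{L,\Sigma}(p)^-$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: triviality of the defect}\label{sec:defect}

\subsection{Setup and notation}
Let $K$ be totally real, and let $\psi$ be a totally odd $p$-adic character of its absolute Galois group, of finite order prime to $p$. Let $E$ be the field cut out by $\psi$, and put $C=\Gal(E/K)$ and $\cO=\Z_p[\psi]$. For a $C$-module $M$, let $M^\psi$ be the direct summand of $M(p)$ on which $\Z_p[C]$ acts through $\psi:\Z_p[C]\to\cO$.

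Let $F/K$ be a finite Galois $p$-extension with group $P$. We write $x(F/K,\psi)$ for the component of $x_{EF/K}$ at the factor $\cO[P]$ of $\Z_p[C\times P]$ given by $\psi$. By Proposition \ref{prop:etnc}, it suffices to prove that all these classes are trivial. Their representatives have unit values, by the abelian case, because $P$ is monomial.

Write the $p$-adic cyclotomic character as $\omega\kappa$, where $\omega$ is the Teichm\"uller character. We call $\psi$ \emph{generic} if it is not a power of $\omega$. In that case the roots of unity of $EF$ have trivial $\psi$-part, so Lemma \ref{lem:matrix} applies.

\subsection{Auxiliary cyclic extensions}
If $\Delta$ is cyclic of order $p^m$ with generator $1+X$, then $k[\Delta]=k[X]/(X^{p^m})$. The next lemma replaces the hypothesis $\mu=0$.

\begin{lemma}\label{lem:aux}
Let $\psi$ be generic, and let $S$ be a finite set containing $S_p$ and the primes ramified in $E$. There is an integer $r$ with the following property. Whenever $p^m>r$, there are a cyclic extension $K'/K$ of degree $p^m$ with group $\Delta$, and a finite set $\Sigma\supseteq S$, such that
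\begin{enumerate}
\item[(i)] the primes in $S$ are inert in $K'$, and $K'/K$ is unramified outside $\Sigma$;
\item[(ii)] the image in $k[\Delta]$ of the $\psi$-component of $\theta_\Sigma(EK'/K)$ does not lie in $(X^{r+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=\dim_k\cl_E^\psi/p$ and $r=|S|+s$. Let $\mathcal{K}\subset(E^\times/p)^\psi$ consist of the classes whose divisor is divisible by $p$. Since $(\cO_E^\times)^\psi=0$, we have $\mathcal{K}\simeq\cl_E^\psi[p]$, and so $\dim_k\mathcal{K}=s$.

No non-zero element of $\mathcal{K}$ becomes a $p$th power in $E(\zeta_{p^m})$, because $\psi\neq\omega$. The class field of $\cl_E^\psi$ is linearly disjoint from $E(\zeta_{p^m})$ over $E$, because $\psi\ne1$. No group is the union of two proper subgroups. Hence, given $0\ne a\in\mathcal{K}$ and a proper subspace of $\cl_E^\psi/p$, Chebotarev's theorem gives a prime of $E$ at which $a$ is not a $p$th power, whose class lies outside that subspace, and which lies above a prime of $K$ that splits completely in $E(\zeta_{p^m})$. Repeating this, we find primes $\fq_1,\dots,\fq_s\notin S$ of $K$ that split completely in $E(\zeta_{p^m})$, such that the primes above them generate $\cl_E^\psi$ and the map
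\begin{equation}\label{eq:K}
\mathcal{K}\longrightarrow\bigoplus_{i=1}^s\bigl((\cO_E/\fq_i\cO_E)^\times/p\bigr)^\psi
\end{equation}
is injective. It is then bijective.

Choose characters $\alpha_v:K_v^\times\to\Z/p^m$ that are unramified and surjective for $v\in S$, and surjective on units for $v=\fq_i$. Let $S_1\supseteq S\cup\{\fq_1,\dots,\fq_s\}$ be a finite set that generates $\cl_K$, and put $\alpha_v=0$ at its other primes.

The group $\cO_{K,S_1}^\times/p^m$ embeds into $K(\zeta_{p^m})^\times/p^m$. The associated Kummer field is a $p$-extension of $K(\zeta_p)$, so it does not contain $E$. By Chebotarev's theorem there is therefore a prime $\fq_0\notin S_1$ that splits completely in $K(\zeta_{p^m})$ but not in $E$, and whose $p^m$th power residue symbol agrees with $-\sum\alpha_v$ on $\cO_{K,S_1}^\times$. This symbol and the $\alpha_v$ together define an id\`ele class character of order $p^m$. Let $K'$ be its class field, and put $\Sigma=S\cup\{\fq_0,\dots,\fq_s\}$. Then (i) holds.

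We claim that $\cl_{EK',\Sigma}^\psi=0$. By Nakayama's lemma, it suffices to consider its $\Delta$-coinvariants modulo $p$. Since $\Delta$ is cyclic, their class field is abelian over $E$. It has the form $MK'$, where $\Gal(M/E)$ is killed by $p$ and equals its own $\psi$-part. The primes above $\Sigma$ split completely in $MK'/EK'$, so the completions of $M$ at these primes lie in those of $EK'$.

It follows that $M/E$ is unramified above $S$, and has residue degree $1$ above $\fq_1,\dots,\fq_s$. It is split above $\fq_0$: a decomposition group there is fixed by a non-trivial subgroup of $C$, and $\psi$ is faithful. It is unramified outside $\Sigma$. The reciprocity law for the elements of $\mathcal{K}$ and the surjectivity of \eqref{eq:K} now show that $M/E$ is unramified above $\fq_1,\dots,\fq_s$. So $M/E$ is unramified everywhere and split above these primes. Hence $M=E$, which proves the claim.

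Apply Lemma \ref{lem:matrix} to the abelian extension $EK'/K$, with $u=1$. The $\psi$-component of $\theta_\Sigma$ is the determinant of a matrix over $\cO[\Delta]$ with cokernel $D_\Sigma^\psi$. We have $D_{\fq_0}^\psi=0$, and the other primes in $\Sigma$ are undecomposed in $K'$. Hence $\dim_kD_\Sigma^\psi/p\le r<p^m$, and (ii) follows from the Smith normal form over $k[\Delta]$.
\end{proof}

\subsection{The M\"obius--Wall congruences}\label{subsec:MW}
Let $\psi$ be generic. Let $\mathcal{F}/K$ be a Galois pro-$p$ extension with group $\cP$, such that $\mathcal{F}$ is a finite extension of $K_\infty$. Let $\Sigma$ be a finite set containing the primes ramified in $E\mathcal{F}$.

For an open subgroup $\cH\le\cP$, let $\lambda_\cH$ be the component at the even character $\omega\psi^{-1}$ of the $\Sigma$-truncated Deligne--Ribet pseudomeasure \cite{DR} of the field $\mathcal{F}^\cH$. This character is non-trivial of order prime to $p$, so $\lambda_\cH\in\cO[[\cH^\ab]]$. For every linear character $\eta$ of $\cH$ of finite order we have
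\begin{equation}\label{eq:interp}
(\kappa\eta^{-1})(\lambda_\cH)=L_\Sigma(0,\psi^{-1}\eta^{-1}).
\end{equation}
For a square matrix $\Xi$ over $\cO[[\cP]]$, let $\Xi_\cH\in\cO[[\cH^\ab]]$ be the determinant obtained by restricting scalars to $\cO[[\cH]]$ and passing to $\cH^\ab$. Call $\Xi$ \emph{regular} if its image over $k[[\Gal(K_\infty/K)]]$ has non-zero determinant.

Fix an open normal subgroup $\cN$ of $\cP$. If $\cH\supseteq\cN$ and $[\cH:\cN]=p^i$, let $\ver_\cH:\cO[[\cH^\ab]]\to\cO[[\cN^\ab]]$ be the ring homomorphism given by the transfer on $\cH^\ab$ and by $\mathrm{Fr}^i$ on $\cO$. Let $\mathbf{m}$ be the M\"obius function of the lattice of subgroups of $\cP/\cN$; in particular $\mathbf{m}(1)=1$.

\begin{prop}[Ritter--Weiss]\label{prop:MW}
Suppose that $a_\cH=\lambda_\cH$ for all $\cH$, or that $a_\cH=\Xi_\cH$ for all $\cH$ with $\Xi$ regular. Then
\[\sum_{\cN\le\cH\le\cP}\mathbf{m}(\cH/\cN)\,\ver_\cH(a_\cH)\in\tr_{\cP/\cN}\,\cO[[\cN^\ab]].\]
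\end{prop}

\begin{proof}
Choose an open subgroup $\Gamma\simeq\Z_p$ of $\cN$ that is central in $\cP$. Let a subscript $\wedge$ denote the result of inverting the elements of $\Z_p[[\Gamma]]$ prime to $p$ and then completing $p$-adically. A regular matrix is invertible over the local ring $\cO[[\cP]]_\wedge$, so it has the same class in $K_1$ as a unit.

Apply \cite[Propositions 5 and 6]{RW11} to the product of $\cP/[\cN,\cN]$ and the cyclic group cut out by $\omega\psi^{-1}$. These two propositions concern units and pseudomeasures respectively, and neither assumes that a $\mu$-invariant vanishes. Their $\omega\psi^{-1}$-components say that our sum lies in $\tr_{\cP/\cN}\,\cO[[\cN^\ab]]_\wedge$.

Since $\Gamma$ is torsion-free, an element of $\cP/\cN$ that stabilises a coset of $\Gamma$ in $\cN^\ab$ fixes it pointwise. So $\cO[[\cN^\ab]]$ has an $\cO[[\Gamma]]$-basis that is permuted by $\cP/\cN$. Each $\cO[[\Gamma]]/p^i$ embeds into $\cO[[\Gamma]]_\wedge/p^i$, and hence the sum is already a trace from $\cO[[\cN^\ab]]$.
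\end{proof}

\subsection{The induction for generic characters}\label{subsec:generic}
We prove that $x(F/K,\psi)$ is trivial, for all $K$ and $\psi$ simultaneously, by induction on
\[|[P,P]|\cdot[P:Z],\]
where $Z$ is the centre of $P$. The abelian case is known. So let $P$ be non-abelian, with $z$ and $p^n=[P:Z]$ as in \S\ref{subsec:log}. The displayed number decreases on passing to $P/\langle z\rangle$ or to a proper subgroup containing $Z$. It is unchanged when $F$ is replaced by its compositum with an abelian $p$-extension of $K$. We may therefore assume that $\kappa\equiv1\bmod p^n$ on the absolute Galois group of $F$.

Suppose in this subsection that $\psi$ is generic. Conditions (i) and (ii) of Lemma \ref{lem:criterion} hold by induction. To verify (iii), fix a normalised representative $u$ and a proper normal subgroup $N\supseteq Z$. Let $R$ be the ring of $P$-invariants of $\cO[N^\ab]$. It is local, with maximal ideal $\fm$, say, and residue field $k$. The finite $R$-module
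\[M=\cO[N^\ab]\big/\bigl(\tr_{P/N}\cO[N^\ab]+p^n\cO[N^\ab]\bigr)\]
is killed by $\fm^l$ for some $l\ge1$. We must show that $u_N-1$ vanishes in $M$.

Let $S$ contain $S_p$, the primes ramified in $EF$, and a prime that splits completely in $F$. Take $r$ from Lemma \ref{lem:aux}, and put $t=rl[P:N]$. Choose $m$ so large that
\begin{equation}\label{eq:m}
(1+X)^{p^m}-1\in(p^n,X^{t+1})\subset\Z[X],
\end{equation}
and take $K'$, $\Delta$ and $\Sigma$ from that lemma. Then $K'\cap F=K$, so $\Gal(FK'/K)=P\times\Delta$.

By induction, $x(FK'/K,\psi)$ has a normalised representative $\tilde u$. After multiplying it by a normalised element of $\nr(\cO[P]^\times)$, we may assume that it maps to $u$ under $P\times\Delta\to P$. Lemma \ref{lem:matrix} gives a matrix $H$ over $\cO[P\times\Delta]$ with $\theta_\Sigma=\tilde uh$, where $h=\nr(H)$. For $Q\le P$ we abbreviate the subscript $Q\times\Delta$ to $Q$. By the abelian case and the normalisation,
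\begin{equation}\label{eq:z}
\tilde u_Q\in1+(z-1)\cO[Q^\ab\times\Delta]\qquad\text{if }z\in Q.
\end{equation}

Now take $\mathcal{F}=FK'K_\infty$ in \S\ref{subsec:MW}, and let $\cN$ be the preimage of $N\times\Delta$ in $\cP$. Let $\gamma$ be a topological generator of the central subgroup $\Gal(\mathcal{F}/FK')$. We identify $z$ with its unique lift to $[\cP,\cP]$, which is central of order $p$. Let $\tau$ be the anti-involution of $\cO[[\cP]]$ given by $g\mapsto\kappa(g)g^{-1}$. It preserves the ideals $(z-1)$ and $(\gamma-1,p^n)$.

Choose $\Xi$ such that the transpose of $\tau(\Xi)$ lifts $H$. After adding the scalar matrix $\tau(\gamma-1)^i$ for a suitable $i\ge1$, we may assume that $\Xi$ is regular. Let $\cH$ be the preimage of $Q\times\Delta$, where $N\le Q\le P$. By \eqref{eq:interp}, the image of $\tau(\lambda_\cH-\Xi_\cH)$ in $\cO[Q^\ab\times\Delta]$ is $(\tilde u_Q-1)h_Q$. So \eqref{eq:z} gives
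\[\lambda_\cH-\Xi_\cH\in(z-1,\gamma-1,p^n).\]
If $\cH\ne\cN$, then $\ver_\cH(z)=z^{[\cH:\cN]}=1$, and so $\ver_\cH$ maps this ideal into $(\gamma-1,p^n)$. We subtract the two cases of Proposition \ref{prop:MW} and apply $\tau$. Only the term with $\cH=\cN$ survives, and we obtain
\[(\tilde u_N-1)\,h_N=0\quad\text{in }M[\Delta].\]

The element $h_N$ lies in $R[\Delta]$. Up to a unit, its image in $k[\Delta]$ is the $[P:N]$th power of the image of $\theta_\Sigma$. By Lemma \ref{lem:aux}(ii), we have $X^{r[P:N]}\in h_NR[\Delta]+\fm R[\Delta]$. Taking $l$th powers, we see that $X^t(\tilde u_N-1)=0$ in $M[\Delta]$. By \eqref{eq:m} we may project to $M[X]/(X^{t+1})$, where this equation reads $X^t(u_N-1)=0$. Hence $u_N-1=0$ in $M$, and Lemma \ref{lem:criterion} shows that $x(F/K,\psi)$ is trivial.

\subsection{The remaining characters}
We keep $P$ and let $\psi$ be arbitrary. Choose a totally real quadratic extension $K_1/K$ that is not contained in $E(\zeta_p)$, and let $\eta$ be its character. For every $m$ there is a dihedral extension $K'/K$ of degree $2p^m$ containing $K_1$. Indeed, by the Grunwald--Wang theorem, $K_1$ has a character of order $p^m$ that is inert at one prime and split at its conjugate, and we divide this character by its conjugate. The field $K'$ is totally real and linearly disjoint from $EF(\zeta_p)$ over $K$.

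Let $K''$ be the fixed field of a subgroup $C_2$ of order $2$ in $\Gal(K'/K)$. The regular character of $\Gal(K'/K)$ equals $1-\eta+2\,\ind_{C_2}(\eta|_{C_2})$. By Proposition \ref{prop:etnc}(i),
\[x(FK'/K',\psi)=x(F/K,\psi)\cdot x(F/K,\psi\eta)^{-1}\cdot x(FK''/K'',\psi\eta)^2.\]
The character $\psi\eta$ is generic over both $K$ and $K''$. So $x(F/K,\psi)=x(FK'/K',\psi)$ by \S\ref{subsec:generic}.

Put $\Delta=\Gal(K'/K_1)$. By induction, $x(FK'/K_1,\psi)$ has a normalised representative $\tilde u$ on $P\times\Delta$. Then $x(FK'/K',\psi)$ is represented by
\[u:\chi\longmapsto\prod_\alpha\tilde u(\chi\alpha),\]
where $\alpha$ runs over the characters of $\Delta$. Every irreducible $\chi$ is induced from a linear character of a subgroup containing $z$. Hence, as in \eqref{eq:z}, $u(\chi)$ is the norm to $\cO'$ of an element of $1+(\zeta_p-1)\cO'[\Delta]$, where $\cO'$ is the ring of integers of an algebraic closure of $\Q_p$.

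The characteristic polynomial of $y\in\cO'[\Delta]$ over $\cO'[\Delta^p]$ is congruent to $Y^p-y^p$ modulo $p$. So the norm maps $1+a\cO'[\Delta]$ into $1+(pa,a^p)\cO'[\Delta^p]$ for $a\in\cO'$. Iterating, we get $u(\chi)\equiv1\bmod p^m$ for all $\chi$. Since $\nr(\cO[P]^\times)$ is open in $\zeta(\Q_p\otimes\cO[P])^\times$, it contains $u$ when $m$ is large.

This completes the induction. Thus $x_{L/K}$ is always trivial, and Theorem \ref{thm:main} follows from Proposition \ref{prop:compare}.\qed

\section{Explicit formulae and the strong Brumer--Stark property}\label{sec:explicit}

\subsection{Proof of Corollary \ref{cor:explicit}}
For $A_\cU=A_L^T$ we have
\[B_\cU\simeq\bigoplus_{v\in S_\ram}W_v/|I_v|\Lambda\ \oplus\ \bigoplus_{v\in T}\Lambda/\Lambda(\phi_v-\Nv).\]
The second sum is c.t., and by Lemma \ref{lem:shift} it changes $\theta$ into $\theta^T$ in Theorem \ref{thm:main}(i). This proves the second formula. We now fix a ramified prime and drop the subscript $v$.

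We claim that
\[\{y\in\cQ:Wy\subseteq\Lambda\}=\epsilon\Lambda+\nu\Lambda.\]
The inclusion $\supseteq$ holds because $W\epsilon=\partial(V)$ and $W\nu=\Lambda\nu$. Conversely, let $Wy\subseteq\Lambda$. Then $(x-1)y\in\Lambda$ for all $x\in I$, and $H^1(I,\Lambda)=0$. So $y\in y_0+e\cQ$ for some $y_0\in\Lambda$. After subtracting $\epsilon y_0$, we may assume that $y=ey$. Then $\phi y=(\phi-1+e)y\in\Lambda$, and so $y\in\Lambda^I=\nu\Lambda$. This proves the claim.

Applying $\sharp$, we see that $\cY$ is the lattice dual to $W$. Hence $(W/|I|\Lambda)^\vee\simeq\Lambda/|I|\cY$, and the first formula follows from \eqref{eq:D}.

For the last formula, suppose first that $j\in G_v$. Then $W\epsilon=\partial(V)=\Lambda$, and so
\begin{equation}\label{eq:nonsplit}
W/|I|\Lambda\simeq\Lambda/|I|\Lambda\epsilon=\Lambda/|I|\cZ.
\end{equation}

Now let $v$ be $p$-cyclic with $j\notin G_v$. We construct a surjection $\Lambda^2\to W$ with kernel $\cZ\rho$, where $\rho\in\cQ^2$, such that $\nr\binom{\rho}{y}=\nr(\phi)^{-1}$ whenever $y\in\cQ^2$ maps to $1$. This suffices. Indeed, taking $y$ with $|I|y\in\Lambda^2$, we get
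\[W/|I|\Lambda\simeq\Lambda^2\Big/(\cZ\oplus\Lambda)\binom{\rho}{|I|y},\]
and we can apply \eqref{eq:D} to the direct sum over $v$.

All the objects involved are induced from $\Z_p[G_v]$, so we may work over that ring. We split it by the idempotent of $I'$. On the factor killed by this idempotent, both $W$ and $\cZ$ are the whole ring. There we take the second projection and $\rho=(\phi^{-1},0)$. On the other factor we may assume that $I=\langle x\rangle$, with $\phi x=x^q\phi$.

The module $W=V/U$ receives the universal crossed homomorphism from $I\rtimes\hat\Z$. So it is generated by $dx$ and $d\phi$, subject to the relations that come from $x^{|I|}=1$ and $\phi x=x^q\phi$. These are
\[r_1=(\nu,0),\qquad r_2=\bigl(\phi-(1+x+\dots+x^{q-1}),\ 1-x^q\bigr).\]
Put $\rho=(e,0)+\phi^{-1}(1-e)r_2$. Then $r_1=\nu\rho$ and $r_2=(\phi-qe)\rho$, so the kernel is $\cZ\rho$. On the $e$-component we can take $y=(0,\phi^{-1})$, and the reduced norm is $\nr(\phi)^{-1}$. On the $(1-e)$-component we can take $y=((x-1)^{-1},0)$, and the reduced norm is
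\[\nr(\phi)^{-1}\,\nr(x^q-1)\,\nr(x-1)^{-1}.\]
This also equals $\nr(\phi)^{-1}$, because $x^q$ is conjugate to $x$.\qed

\subsection{Proof of Corollary \ref{cor:strong}}
In (i) we can take $q_v=1$ whenever $j\notin G_v$. Then $\epsilon_v\in\cZ_v$ for every ramified $v$, and the claim follows from Corollary \ref{cor:explicit} and \eqref{eq:D}.

For (ii), let $D$ and $I$ be the Galois group and the inertia group of the given local extension. By Krasner's lemma and passage to a decomposition field, it is the completion at a prime $v_0$ of an extension $F/K$ of totally real fields with group $D$. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, there is a totally odd character $\psi$ of $K$ of $2$-power order that is trivial at $v_0$ and has local order greater than $|D|$ at the other primes ramified in $F$. Let $E$ be the field cut out by $\psi$, and put $L=EF$.

Then $G=C\times D$ with $C$ a cyclic $2$-group, and $G_{v_0}=D$. For every other ramified prime $v$ we have $G_v\cap C\ne1$, and so $j\in G_v$.

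Suppose that $\theta_{S_\ram}^T\in\Fitt(A_L^T)$. We show that $v_0$ is then $p$-central. Pass to the factor $\Lambda'=\cO[D]$ of $\Lambda$ given by $\psi$, and write $W=\Lambda'W_{v_0}$ and $\epsilon=\epsilon_{v_0}$. By Corollary \ref{cor:explicit}, \eqref{eq:nonsplit} and Lemma \ref{lem:shift}, we can cancel the invertible factors $\theta^T$ and $\nr(\epsilon_v)$ for $v\neq v_0$. This gives
\begin{equation}\label{eq:star}
\nr(y\epsilon)\in\Fitt(W/\Lambda'y)
\end{equation}
for $y=|I|$. Now let $y$ vary over the elements of $W$ that are invertible in $\Q_p\otimes\Lambda'$. Applying Lemma \ref{lem:shift} to a free sublattice common to two of the $\Lambda'y$, we see that $\nr(y)^{-1}\Fitt(W/\Lambda'y)$ is independent of $y$. So \eqref{eq:star} holds for all these $y$, and they are dense in $W$. Recall that $W$ receives the universal crossed homomorphism from $\tilde D=I\rtimes\hat\Z$, and that $W\epsilon$ is the augmentation ideal of $\Lambda'$.

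\emph{Step 1: $D$ has a normal $p$-complement.} Let $\bar k$ be an algebraic closure of $k$. Suppose that $H^1(D,M)\ne0$ for some non-trivial simple $\bar k[D]$-module $M$. The space $\Hom_{\Lambda'}(W,M)$ contains all $1$-cocycles of $D$, so its dimension exceeds that of $M$. Hence $W/\Lambda'y$ has a non-zero map to $M$ for every $y$.

Since $D$ is soluble, $M$ lifts to an irreducible character $\chi$ by the Fong--Swan theorem. It follows that no element of $\Fitt(W/\Lambda'y)$ has a unit as its $\chi$-component. But we can choose $y$ such that $y\epsilon$ acts as the identity on $M$. This contradicts \eqref{eq:star}. So no such $M$ exists, and the trivial module is the only simple module in the principal block. This is equivalent to the existence of a normal $p$-complement.

\emph{Step 2: the maximal $p$-quotient.} Let $P$ be the maximal $p$-quotient of $D$, and let $\bar I$ be the image of $I$ in it. We must show that $\bar I$ is cyclic and central, and we may assume that $\bar I\ne1$. Put $R=\cO[P^\ab]$, with maximal ideal $\fm$, and $W_R=R\otimes_{\Lambda'}W$. By \eqref{eq:star} and continuity,
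\[g-1\in\Fitt_R(W_R/R\,dg)\qquad\text{for all }g\in\tilde D.\]

Take $g$ with non-trivial image in $P^\ab/p$. Then $g-1\notin\fm^2$, so $W_R/R\,dg$ is cyclic. Hence $W_R/\fm W_R=k\otimes\tilde D^\ab$ has dimension at most $2$. It follows that $\bar I$ is generated, as a normal subgroup of $P$, by the image of a single element $x\in I$.

Next take $g=\phi$, a Frobenius element. Then $\phi-1$ annihilates $W_R/R\,d\phi$, and so
\[d(\phi x\phi^{-1}x^{-1})=(1-x)\,d\phi+(\phi-1)\,dx=a\,d\phi\]
for some $a\in R$. Applying $\partial$ gives $a(\phi-1)=0$. Thus $a\,d\phi=a'\,d(\phi^f)$, where $a'\in R$ and $f$ is the order of $\phi$ in $P^\ab$.

The kernel of $\partial:W_R\to R$ is $\cO\otimes N^\ab(p)$, where $N=\ker(\tilde D\to P^\ab)$. In this module the class of $[\phi,x]$ is $a'$ times the class of $\phi^f$. Mapping $N$ to $\hat\Z$ shows that $a'$ has augmentation zero. Mapping $N$ to $[P,P]/[P,[P,P]]$ then shows that $[\phi,x]$ is trivial in this group, which it generates. Hence $P$ is abelian, and $\bar I$ is cyclic and central.\qed

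\subsection{Examples}

\begin{example}
Let $F$ be the splitting field of $X^3-X^2-3X+1$, a polynomial of discriminant $148$. Put $L=F(\sqrt{-7})$, $K=\Q$ and $p=3$. Then $G\simeq\langle j\rangle\times S_3$. The ramified primes are $2$, $7$ and $37$, and all are tame. At $2$, the decomposition group is $S_3$ and the inertia group has order $3$, so $q_2=2$.

Let $\chi$ be the quadratic character of $\Q(\sqrt{-259})\subset L$. It is ramified at $7$ and $37$, and $\chi(\phi_2)=-1$. Hence $\chi(\cZ_7)=\chi(\cZ_{37})=\Z_3$ and $\chi(\cZ_2)=3\Z_3$. For $S=\{2,7,37\}$ and admissible $T$, Corollary \ref{cor:explicit} gives
\[\chi\bigl(\Fitt(A_L^T)\bigr)=3\chi(\theta^T)\Z_3,\qquad\text{whereas}\qquad\chi(\theta_S^T)=2\chi(\theta^T).\]
So the strong Brumer--Stark property fails at $3$ for this tame extension, in which $3$ is unramified. By Corollary \ref{cor:strong}(i), this cannot happen for abelian $G$.
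\end{example}

\begin{example}
Let $P=\langle x,y\rangle$ be the non-abelian group of order $p^3$ and exponent $p$. Let $v_1$ and $v_2$ be distinct primes congruent to $1$ modulo $p$. By Neukirch's theorem \cite[(9.5.5)]{NSW}, there is an extension $F/\Q$ with group $P$ such that $G_{v_1}=I_{v_1}=\langle x\rangle$ and $G_{v_2}=I_{v_2}=\langle y\rangle$. Let $L$ be the compositum of $F$ with an imaginary quadratic field in which $v_1$ and $v_2$ split and the other primes ramified in $F$ are inert. Then $\Lambda=\Z_p[P]$, and $\cY_v$ is free for $v\ne v_1,v_2$.

Let $\chi$ be an irreducible character of degree $p$, and abbreviate the subscript $v_i$ to $i$. There is an integral representation with character $\chi$ in which $e_i$ is the diagonal matrix with entries $(1,0,\dots,0)$. In it, every element of $\cY_i$ is integral with first column divisible by $p$. So the $\chi$-component of $\cD(\cY_1)\cD(\cY_2)$ is divisible by $p^2$. On the other hand, $\cD(\cY_1\oplus\cY_2)$ contains
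\[\nr\begin{pmatrix}1-e_1&pe_2\\pe_1&1-e_2\end{pmatrix},\]
whose $\chi$-component is $-p^2\chi(e_1e_2)=-p$. Therefore
\[\Fitt\bigl((A_L^T)^\vee\bigr)\supsetneq(\theta^T)^\sharp\prod_{v\in S_\ram}\cD(\cY_v).\]
Thus the product form of Kurihara's formula does not extend to non-abelian groups.
\end{example}

\end{document}
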